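\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathscr D}
\newcommand{\hol}{\mathscr O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\title{Orders of poles of Igusa zeta functions for locally quasi-homogeneous divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the orders of the poles of the $p$-adic zeta functions of a locally quasi-homogeneous free divisor $f=0$ in terms of the composition factors of $\D[s]f^s/\D[s]f^{s+1}$. We also prove the strong monodromy conjecture with multiplicities for locally quasi-homogeneous divisors whose singular locus has dimension at most one. Both results hold in any number of variables and at every prime.
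\end{abstract}

\section*{Introduction}

Let $K$ be a finite extension of $\mathbb Q_p$ and let $f\in K[x_1,\dots,x_n]$ be a non-constant reduced polynomial. The subject of this paper is the order of the poles of Igusa's zeta functions
$$Z_f(s,\psi,\varphi)=\int_{K^n\setminus f^{-1}(0)}\varphi(x)\,\psi(f(x))\,|f(x)|^s\,dx .$$
Here $\psi$ is a unitary character of $K^\times$, and $\varphi$ is locally constant with compact support. We fix an isomorphism $\overline K\simeq\CC$ and write $D\subset\CC^n$ for the divisor $f=0$. For a real number $\alpha$, let $M_\alpha$ be the largest submodule of $\D[s]f^s/\D[s]f^{s+1}$ on which $s+\alpha$ is nilpotent. The order of nilpotency is the multiplicity of $-\alpha$ as a root of the Bernstein--Sato polynomial $b_f(s)$. Our main results are the following (theorem \ref{thA} and corollary \ref{corB}).

\medskip\noindent
{\bf (A)} Suppose that $D$ is a locally quasi-homogeneous free divisor. If $Z_f(s,\psi,\varphi)$ has a pole of order $k$ with real part $-\alpha$, then $M_\alpha$ has $k$ composition factors whose supports form a strictly increasing chain. In particular $b_f(-\alpha)=0$.

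\medskip\noindent
{\bf (B)} Suppose that $D$ is locally quasi-homogeneous, not necessarily free, and that its singular locus has dimension at most one. If $Z_f(s,\psi,\varphi)$ has a pole of order $k$ with real part $-\alpha$, then $(s+\alpha)^k$ divides $b_f(s)$.

\medskip
The strong monodromy conjecture of Igusa and Denef--Loeser predicts that the real parts of the poles are roots of $b_f$. It is usually stated for almost all completions of a number field (see \cite{De,Ig}). The conclusion of {\bf (B)} is its form with multiplicities. Neither {\bf (A)} nor {\bf (B)} assumes good reduction.

Loeser \cite{Lo} treated plane curves, and Kimura, Sato and Zhu \cite{KSZ} treated irreducible regular prehomogeneous vector spaces. For hyperplane arrangements the conjecture is due to Walther \cite{Wa} in the tame case and to Davis and Yang \cite{DY} in general. Particular kinds of poles of arbitrary polynomials are handled in \cite{BSZ,Es}. The works closest to {\bf (B)} are those of Bath and Veys \cite{BV} and M.~Saito \cite{MS}. They study the conjecture for cones over projective hypersurfaces with isolated weighted homogeneous singularities. Every reduced cone of this kind satisfies the hypotheses of {\bf (B)}.

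The starting point is the theorem of Calder\'on-Moreno and Narv\'aez-Macarro \cite{CN} that, for a locally quasi-homogeneous free divisor, the annihilator of $f^s$ is generated by operators of order one. The idea of deriving a root from such a presentation, by mapping onto a Dirac module when no logarithmic field has the wrong trace, comes from \cite{Wa,BV}. Rescaling a $p$-adic integral by a one-parameter group is classical \cite{Ig}, and so is the use of maximal tori of automorphisms of a singularity (cf.\ \cite{Mu,GS}). We run these arguments along the whole logarithmic stratification. The step that gives multiplicities is an alternative in linear algebra. Either the logarithmic equations have a distribution solution on which $s+\alpha$ acts non-trivially, or there is a one-parameter group which forces the top coefficient of the pole to vanish.

We do not prove the form with multiplicities for all locally quasi-homogeneous free divisors. We obtain it under a condition on the strata (theorem \ref{thB}) and for Coxeter discriminants (example \ref{cox}).

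Section 1 introduces resonant strata, and section 2 constructs local models over $K$. Section 3 deals with the module $\D[s]f^s/\D[s]f^{s+1}$. Results {\bf (A)} and {\bf (B)} are proved in sections 4 and 5. The last section contains examples and the question left open.

\section{Locally quasi-homogeneous divisors and resonant strata}

We write $\Der(\log f)$ for the vector fields $\delta$ such that $\chi_\delta:=\delta(f)/f$ is regular. For $x\in D$, let $L_x\subset T_x\CC^n$ be the space of their values at $x$, and put $r(x)=\dim L_x$. If $\delta$ is logarithmic and $\delta(x)=0$, its linear part preserves $L_x$, because logarithmic fields are closed under brackets. We denote by $\tr_x\delta$ the trace of this linear part on $T_x\CC^n/L_x$. Signs are chosen so that $\sum w_ix_i\partial_i$ has eigenvalues $w_i$.

\begin{definition}
A point $x\in D$ is \emph{$\alpha$-resonant} if $\tr_x\delta=\alpha\,\chi_\delta(x)$ for every logarithmic field $\delta$ vanishing at $x$.
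\end{definition}

By flatness it makes no difference whether one uses algebraic, convergent or formal fields. Thus $r(x)$ and resonance depend only on the formal germ of $(\CC^n,D)$ at $x$.

Recall that $D$ is \emph{locally quasi-homogeneous} if at each of its points it has, in suitable analytic coordinates, a weighted homogeneous equation with positive weights. We assume this throughout.

\begin{lemma}\label{model}
Let $x\in D$ and $r=r(x)$. There are analytic coordinates $(y,z)\in\CC^{n-r}\times\CC^r$ centered at $x$ in which $f=g(y)$, where $g$ is a weighted homogeneous polynomial with positive weights, all of whose logarithmic fields vanish at $0$.
\end{lemma}

\begin{proof}
Start with a weighted homogeneous equation $g$ of degree $d$, in coordinates $y_i$ of weights $w_i$. Suppose that some logarithmic field does not vanish at $0$. After scaling, one of its homogeneous components $\delta$ satisfies $\delta(y_j)=1$ for some $j$. Then $\delta(g)$ is a multiple of $g$ of degree $d-w_j$, so it is zero. The flow of $\delta$ gives coordinates in which $g$ becomes $g|_{y_j=0}$. We repeat this as long as possible. Finally, if $f=ug$ with $u$ a unit, we replace $y_i$ by $u^{w_i/d}y_i$.
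\end{proof}

In these coordinates $\Der(\log f)$ is generated by the $\partial_{z_i}$ and by $\Der(\log g)$. The Euler field of $g$ vanishes only at $y=0$. Hence the points near $x$ with $y\neq0$ have a larger value of $r$.

It follows that the locally closed algebraic set $\{x\in D: r(x)=r\}$ is smooth of dimension $r$. Its connected components, for all $r$, are the \emph{strata} of $D$; they are the logarithmic strata of \cite{KS}. There are finitely many of them. The local product structure shows that the closure of a stratum is a union of strata. It also shows that $x$ is $\alpha$-resonant if and only if
\begin{equation}\label{res}
(\dv\delta)(0)=\alpha\,\chi_\delta(0)\qquad\text{for all }\delta\in\Der(\log g).
\end{equation}
So resonance is a property of strata. The strata of dimension $n-1$ make up the smooth locus of $D$, and they are $\alpha$-resonant exactly for $\alpha=1$. The other strata are called \emph{singular}.

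\begin{definition}
For $x\in\CC^n$, let $c_x(\alpha)$ be the largest $k\geq0$ for which there are $\alpha$-resonant strata $S_1,\dots,S_k$ with
$x\in\overline S_1\subsetneq\dots\subsetneq\overline S_k$.
\end{definition}

\section{Models over a $p$-adic field}

The coordinates of lemma \ref{model} need not be defined over $K$. The next proposition provides coordinates which are, together with a large torus of symmetries.

\begin{proposition}\label{Kmodel}
Let $x\in D(K)$, $r=r(x)$ and $c=n-r$. There exist $g\in K[y_1,\dots,y_c]$ and a torus $T\subset GL_c$ defined over $K$ with the following properties.
\begin{enumerate}
\item The torus $T$ acts on $g$ through a character, and it has a cocharacter $\lambda_0$ over $K$ all of whose weights are positive.
\item There is a $K$-analytic isomorphism $\Phi:(K^c\times K^r,0)\to(K^n,x)$ such that $f(\Phi(y,z))$ is a unit times $g(y)$. The conclusion of lemma \ref{model} holds with the same $g$.
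\item Let $H$ be the algebraic group of polynomial automorphisms of $\CC^c$ which commute with $\lambda_0$ and preserve $\CC g$. Then $T$ is a maximal torus of $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $\Der(\log f)$ is generated by fields defined over $K$. A formal logarithmic field which does not vanish at $x$ can be straightened to $\partial_z$, and then $f$ is a unit times a series independent of $z$. After $r$ such steps, $(f)=(h)$ with $h\in R=K[[y_1,\dots,y_c]]$. The germ $h=0$ is a section of $D$ transversal to $L_x$. By lemma \ref{model}, it is formally isomorphic over $\CC$ to a weighted homogeneous germ.

Let $\mm$ be the maximal ideal of $R$. For $j\geq2$, consider the pairs $(\sigma,u)$ consisting of an automorphism and a unit of $R/\mm^j$ such that $\sigma(h)=uh$. They form a linear algebraic group $G_j$ over $K$, with product $(\sigma\sigma',\sigma(u')u)$. The truncations $G_{j+1}\to G_j$ have unipotent kernels. The images of the $G_k$ in $G_j$ stabilize, for large $k$, to a subgroup $G'_j$, and the maps $G'_{j+1}\to G'_j$ are surjective. The inverse limit is the group of formal automorphisms preserving $(h)$.

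Choose a maximal torus $T$ of $G'_2$ defined over $K$. We lift it successively to maximal $K$-tori of all the $G'_j$. This is possible because the inverse image of a torus is an extension of it by a unipotent group, and a maximal $K$-torus of this extension maps isomorphically onto it. Thus $T$ acts faithfully on $R$ and preserves $(h)$.

By complete reducibility, the maps $\mm\to\mm/\mm^2$ and $(h)\to(h)/\mm h$ have equivariant sections over $K$. The first gives coordinates in which $T$ is linear. The second gives a generator $g$ of $(h)$ on which $T$ acts through a character.

Over $\CC$, weighted homogeneity gives a cocharacter of $G'_2$ with positive weights on $\mm/\mm^2$. It is conjugate to a cocharacter of $T$. The sum of the Galois conjugates of the latter is defined over $K$ and still has positive weights. We call it $\lambda_0$. Since $g$ is homogeneous for $\lambda_0$, it is a polynomial. This proves 1.

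The equation $f(\Phi(y,z))=u(y,z)g(y)$ now has a formal solution over $K$, with $\Phi$ invertible and $u$ a unit. By Artin's theorem \cite{Ar}, valid over valued fields of characteristic zero, a formal solution of analytic equations can be approximated to any order by convergent solutions. Applying this over $K$ and over $\CC$ gives 2.

Finally, $H$ contains $T$ and maps compatibly to all the $G'_j$. The kernels decrease and have trivial intersection, so $H$ embeds in $G'_j$ for large $j$. Since $T$ is maximal there, 3 follows.
\end{proof}

\begin{corollary}\label{torus}
For every $\delta\in\Lie H$ there is $\delta'\in\Lie T$ such that $d\eta(\delta)=d\eta(\delta')$ for all characters $\eta$ of the identity component $H^\circ$.
\end{corollary}

\begin{proof}
The quotient of $H^\circ$ by the common kernel of its characters is a torus, and a maximal torus of $H^\circ$ maps onto it.
\end{proof}

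Note that $\Lie H$ consists of the logarithmic fields of $g$ which have degree zero for $\lambda_0$. The linear forms $\delta\mapsto(\dv\delta)(0)$ and $\delta\mapsto\chi_\delta(0)$ on $\Der(\log g)$ depend only on the component of degree zero. On $\Lie H$ they are the differentials of two characters: the Jacobian determinant at $0$, and the character by which $H$ acts on $g$.

\section{The module $\D[s]f^s/\D[s]f^{s+1}$}

\begin{definition}
The polynomial $f$ is of \emph{differential linear type} if, at every point, $\Ann_{\D[s]}f^s$ is generated by the operators $\delta-s\chi_\delta$ with $\delta\in\Der(\log f)$.
\end{definition}

\begin{proposition}\label{lt}
If the locally quasi-homogeneous divisor $D$ is free, or if its singular locus has dimension at most one, then $f$ is of differential linear type.
\end{proposition}

\begin{proof}
The free case is \cite[cor.~5.8]{CN}. In the other case, let $J\subset\hol_x$ be the Jacobian ideal at a point $x\in D$. By \cite[prop.~3.2]{CN}, if $J$ is of linear type then $\Ann_\D f^s$ is generated by the fields which kill $f$. There is a field $E$ with $E(f)=f$, and adding $E-s$ then gives generators of $\Ann_{\D[s]}f^s$. So it is enough to show that $J$ is of linear type.

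This is clear at smooth points and at isolated singularities. Suppose that $J$ has height $n-1$. By lemma \ref{model}, $J$ is generated by $n-1$ elements at a general point of each branch of the singular locus. Let $a_1,\dots,a_n$ be general linear combinations of the partial derivatives of $f$. Then $a_1,\dots,a_{n-1}$ is a regular sequence, and the ideal $I$ which it generates agrees with $J$ at the minimal primes of $J$. All associated primes of $I$ have height $n-1$, and after localizing at any of them $a_n$ either lies in $I$ or is a unit. Hence $I:a_n=I:a_n^2$. So $a_1,\dots,a_n$ is a $d$-sequence, and ideals generated by $d$-sequences are of linear type \cite{Hu}.
\end{proof}

For the rest of this section $f$ is of differential linear type. For $x\in D$ we write the local Bernstein--Sato polynomial as $b_x(s)=(s+1)\tilde b_x(s)$. It divides $b_f(s)$. The following fact is standard.

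\begin{lemma}\label{red}
Let $u$ be an element of a $\D_x[s]$-module. If $u$ is killed by $f$, by the partial derivatives of $f$ and by all the $\delta-s\chi_\delta$, then $\tilde b_x(s)u=0$.
\end{lemma}

\begin{proof}
Write the functional equation as $b_x(s)f^s=(h+\sum P_i\partial_i)f^{s+1}$ with $h\in\hol_x[s]$. Setting $s=-1$ shows that $s+1$ divides both $b_x$ and $h$. Dividing by $s+1$, we find that $\tilde b_x(s)$ belongs to the left ideal generated by $\Ann f^s$, by $f$ and by the $\partial_i(f)$.
\end{proof}

We let holomorphic differential operators act on distributions in the usual way. For a holomorphic field $\delta$ and a test function $\phi$,
$$(\delta v)(\phi)=-v\big(\delta(\phi)+(\dv\delta)\phi\big).$$
Let $\Delta$ be the Dirac distribution at $y=0$. In the coordinates of lemma \ref{model}, we regard a distribution in $y$ as a distribution in $(y,z)$ which is constant in $z$.

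\begin{proposition}\label{factor}
Let $S$ be an $\alpha$-resonant stratum. Then $M_\alpha$ has a composition factor with support $\overline S$. If $S$ is singular, then $\tilde b_x(-\alpha)=0$ for $x\in S$.
\end{proposition}

\begin{proof}
Let $x\in S$. By (\ref{res}), $(\delta+\alpha\chi_\delta)\Delta=0$ for all logarithmic fields $\delta$. Also $f\Delta=0$. If $S$ is singular, the partial derivatives of $f$ kill $\Delta$ too. Letting $s$ act as $-\alpha$, lemma \ref{red} gives the second assertion.

In all cases, $f^s\mapsto\Delta$ defines a surjection near $x$ from $M_\alpha$ onto the simple module $\D\Delta$, whose support is $S$. Take a composition series of the algebraic regular holonomic module $M_\alpha$. The first term on which this surjection is non-zero gives a composition factor $N$ which maps onto $\D\Delta$ near $x$. The de Rham complex of $N$ is an intersection complex on an irreducible variety (cf.\ \cite{HTT}). So, even locally, $N$ has no non-zero quotient whose support has smaller dimension. Therefore the support of $N$ is $\overline S$.
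\end{proof}

\section{Orders of poles}

Fix $\psi$ and a complex number $s_0$ with real part $-\alpha$. The functions $Z_f(s,\psi,\varphi)$ are meromorphic, with poles of order at most $n$ \cite{Ig}. For an open set $V\subset K^n$, consider the largest order of a pole at $s_0$ among all $\varphi$ supported in $V$. Let $o(x)$ be the minimum of this number over the neighborhoods $V$ of $x$. Then $o(x)=0$ if $f(x)\neq0$. By partitioning the support of $\varphi$, we see that the order of the pole of $Z_f(s,\psi,\varphi)$ at $s_0$ is at most the maximum of $o$ on that support.

Let $x\in D(K)$ and take $g,T,\Phi$ as in proposition \ref{Kmodel}. To a cocharacter $\lambda$ of $T$ we attach the integers $m(\lambda)$ and $e(\lambda)$ given by
$$\det\lambda(t)=t^{m(\lambda)},\qquad g(\lambda(t)y)=t^{e(\lambda)}g(y).$$
Both are additive in $\lambda$ and invariant under the Galois group.

\begin{lemma}\label{scale}
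Let $\lambda$ be a cocharacter of $T$ defined over $K$, with fixed subspace $F\subset K^c$. Let $V\subset K^c$ be a small neighborhood of $0$, and let $k\geq 0$ be an upper bound for $o(\Phi(y,0))$, $y\in V\setminus F$.
\begin{enumerate}
\item If $m(\lambda)\neq\alpha e(\lambda)$, then $o(x)\leq k$.
\item If $e(\lambda)\neq0$, then $o(x)\leq k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f\circ\Phi=ug$. The functions $|u|$ and $\psi(u)$, and the absolute value of the Jacobian of $\Phi$, are constant near $0$. Every test function is a sum of products $\varphi_1(y)\varphi_2(z)$. Hence, for small $y$, the number $o(\Phi(y,0))$ equals the corresponding number for $g$ at $y$.

Let $\varpi$ be a uniformizer, $|\varpi|=q^{-1}$, and put $\varphi'=\varphi-\varphi\circ\lambda(\varpi)^{-1}$. A change of variables gives
$$\big(1-\psi(\varpi)^{e(\lambda)}q^{-m(\lambda)-e(\lambda)s}\big)\,Z_g(s,\psi,\varphi)=Z_g(s,\psi,\varphi').$$
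The function $\varphi'$ is locally constant and vanishes on $F$. If the support of $\varphi$ is close enough to $0$, the support of $\varphi'$ therefore lies in $V\setminus F$. Then the right hand side has a pole of order at most $k$ at $s_0$. The factor on the left does not vanish at $s_0$ in case 1, and it has only simple zeros in case 2.
\end{proof}

We always take $V$ so small that $\Phi(V\times0)$ misses every stratum closure which does not contain $x$. Let $y\in V\setminus\{0\}$ with $g(y)=0$, and put $x'=\Phi(y,0)$. The map $\Phi$ identifies the formal germ of $D$ at $x'$ with that of $\{g=0\}\times\CC^r$ at $(y,0)$, and the Euler field of $g$ does not vanish at $y$. Hence
\begin{equation}\label{near}
r(x')>r(x),\quad\text{and the closure of the stratum of $x'$ contains $x$.}
\end{equation}

\begin{proposition}\label{step}
Let $k\geq0$ be an upper bound for $o(x')$ over the points $x'\in D(K)$ which satisfy (\ref{near}). Then $o(x)\leq k+1$. If $x$ is not $\alpha$-resonant, then $o(x)\leq k$.
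\end{proposition}

\begin{proof}
The first assertion is lemma \ref{scale} for $\lambda_0$. Suppose that $x$ is not $\alpha$-resonant. By (\ref{res}) and corollary \ref{torus}, the linear form $\delta\mapsto(\dv\delta)(0)-\alpha\chi_\delta(0)$ is non-zero on $\Lie T$. So some cocharacter over $\overline K$ satisfies $m\neq\alpha e$. The sum of its Galois conjugates has the same property, and lemma \ref{scale} applies to it.
\end{proof}

\begin{theorem}\label{thA}
Let $D$ be locally quasi-homogeneous. Then $o(x)\leq c_x(\alpha)$ for all $x\in K^n$. Suppose moreover that $f$ is of differential linear type, for instance that $D$ is free. If $Z_f(s,\psi,\varphi)$ has a pole of order $k$ with real part $-\alpha$, then $M_\alpha$ has $k$ composition factors whose supports form a strictly increasing chain.
\end{theorem}

\begin{proof}
We prove the inequality on $D(K)$ by descending induction on $r(x)$. Let $x'$ satisfy (\ref{near}). A chain of resonant strata counted by $c_{x'}(\alpha)$ is also counted by $c_x(\alpha)$, and all its members have dimension greater than $r(x)$. So $c_{x'}(\alpha)\leq c_x(\alpha)$. If $x$ is $\alpha$-resonant, its stratum can be added to the chain, and $c_{x'}(\alpha)\leq c_x(\alpha)-1$. Proposition \ref{step} completes the induction. The last assertion follows from proposition \ref{factor}.
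\end{proof}

\section{Poles and multiplicities of roots}

In this section $f$ is of differential linear type and $x\in D(K)$ is a singular $\alpha$-resonant point. We keep the notation of proposition \ref{Kmodel}. Let $w_i$ be the weights of $\lambda_0$ and $E=\sum w_iy_i\partial_{y_i}$. Applying (\ref{res}) to $E$ shows that $\alpha$ is rational.

Let $\Gamma\subset\CC^c$ consist of the origin and of the singular $\alpha$-resonant points of $g=0$ at which the logarithmic fields span a line. These conditions are invariant under $H$ and under the Galois group. By section 1, $\Gamma$ is a union of finitely many curves $C_1,\dots,C_l$, each the closure of an orbit of $\lambda_0$, or else $\Gamma=\{0\}$ and $l=0$. The normalization $\nu_j:\CC\to C_j$ is given by monomials in a parameter $t$, and it is an immersion for $t\neq0$.

A field $\delta\in\Der(\log g)$ is tangent to $C_j$ and vanishes at $0$. So it lifts along $\nu_j$ to a field $a(t)\,t\partial_t$ with $a$ holomorphic. Indeed, if $y_i\circ\nu_j$ is a non-zero monomial of least degree, then $\delta(y_i)\circ\nu_j$ is divisible by it. We put
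$$\eta_j(\delta)=a(0),\qquad\chi(\delta)=\chi_\delta(0).$$
The linear form $\eta_j$ depends only on the component of $\delta$ of degree zero. On $\Lie H$ it is the differential of the character by which $H^\circ$ rescales $t$.

\begin{proposition}\label{double}
If $\chi$ is a linear combination of $\eta_1,\dots,\eta_l$, then $(s+\alpha)^2$ divides $\tilde b_x(s)$.
\end{proposition}

\begin{proof}
Let $\delta\in\Der(\log g)$ have lift $a(t)\,t\partial_t$ along $\nu_j$. We first show that
\begin{equation}\label{div}
(\dv\delta-\alpha\chi_\delta)\circ\nu_j=t\,a'(t).
\end{equation}
Both sides are $\CC$-linear in $\delta$. They vanish for $\delta=E$, because $x$ is resonant and the function $a$ is then a non-zero constant. To check (\ref{div}) at $t_0\neq0$, we may therefore subtract a multiple of $E$ and assume that $\delta$ vanishes at $y=\nu_j(t_0)$. Then $(\dv\delta)(y)$ is the trace of the linear part of $\delta$ at $y$. The tangent line of $C_j$ contributes $t_0a'(t_0)$. The normal space contributes $\alpha\chi_\delta(y)$, because $y$ is resonant. This proves (\ref{div}).

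Let $dA$ be Lebesgue measure on $\CC$. For a smooth function $h$ with compact support, put
$$\mathrm{Pf}(h)=\frac1\pi\lim_{\rho\to0}\Big(\int_{|t|>\rho}h\,\frac{dA}{|t|^2}+2\pi h(0)\log\rho\Big).$$
Since $\partial_t(1/\bar t)$ is $\pi$ times the Dirac distribution, we have $\mathrm{Pf}(t\partial_th)=-h(0)$.

Define a distribution $v_j$ near $0\in\CC^c$ by $v_j(\phi)=\mathrm{Pf}(\phi\circ\nu_j)$. With $h=\phi\circ\nu_j$, formula (\ref{div}) gives
$$\big((\delta+\alpha\chi_\delta)v_j\big)(\phi)=-\mathrm{Pf}\big(a\,t\partial_th+ta'h\big)=-\mathrm{Pf}\big(t\partial_t(ah)\big)=a(0)\phi(0).$$
That is, $(\delta+\alpha\chi_\delta)v_j=\eta_j(\delta)\Delta$. Write $\chi=\sum\gamma_j\eta_j$ and put $v=\sum\gamma_jv_j$. Then, for all $\delta\in\Der(\log g)$,
$$(\delta+\alpha\chi_\delta)v=\chi_\delta\Delta,\qquad(\delta+\alpha\chi_\delta)\Delta=0.$$

Now take distributions with coefficients in $\CC[\varepsilon]/(\varepsilon^2)$, and let $s$ act as $-\alpha+\varepsilon$. The two equations say that $u=\Delta+\varepsilon v$ is killed by every $\delta-s\chi_\delta$. It is also killed by the $\partial_{z_i}$. The function $g$ and its partial derivatives vanish on $\Gamma$, so they kill $u$ as well. Lemma \ref{red} gives $\tilde b_x(s)u=0$. Since $(s+\alpha)u=\varepsilon\Delta\neq0$ and $(s+\alpha)^2u=0$, the result follows.
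\end{proof}

\begin{proposition}\label{fix}
If $\chi$ is not a linear combination of $\eta_1,\dots,\eta_l$, then $T$ has a cocharacter $\lambda$ over $K$ which fixes $\Gamma$ pointwise and satisfies $e(\lambda)\neq0$.
\end{proposition}

\begin{proof}
There is a logarithmic field $\delta$ with $\chi(\delta)\neq0$ and $\eta_j(\delta)=0$ for all $j$. We may replace it by its component of degree zero and then, by corollary \ref{torus}, by an element of $\Lie T$. The forms $\chi$ and $\eta_j$ take integer values on the lattice of cocharacters, which spans $\Lie T$. So there is a cocharacter over $\overline K$ with $e\neq0$ which acts trivially on every $C_j$. As $\Gamma$ is Galois invariant, the sum of the conjugates of this cocharacter has the same properties.
\end{proof}

\begin{theorem}\label{thB}
Let $D$ be locally quasi-homogeneous and let $f$ be of differential linear type. Suppose that any two singular $\alpha$-resonant strata with $S\subset\overline{S'}$ satisfy $\dim S'\leq\dim S+1$. If $Z_f(s,\psi,\varphi)$ has a pole of order $k$ with real part $-\alpha$, then $(s+\alpha)^k$ divides $b_f(s)$.
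\end{theorem}

\begin{proof}
Let $\mu$ be the multiplicity of $-\alpha$ in $b_f$. We prove that $o(x)\leq\mu$ for all $x\in D(K)$, by descending induction on $r(x)$. If $x$ is not $\alpha$-resonant, this follows from proposition \ref{step}. If $x$ is smooth and $\alpha$-resonant, then $\alpha=1$ and $o(x)\leq1\leq\mu$.

Let $x$ be singular and $\alpha$-resonant. Put $\iota=1$ if $\alpha=1$, and $\iota=0$ otherwise. A chain of $\alpha$-resonant strata contains at most $\iota$ strata which are not singular. Also, $\mu$ is at least $\iota$ plus the multiplicity of $-\alpha$ in $\tilde b_x$.

Suppose first that $\chi$ is a combination of the $\eta_j$. The hypothesis on the strata gives $c_x(\alpha)\leq2+\iota$. By theorem \ref{thA} and proposition \ref{double},
$$o(x)\leq2+\iota\leq\mu.$$

Otherwise, take $\lambda$ as in proposition \ref{fix}. Let $y\in V\setminus\Gamma$ and $x'=\Phi(y,0)$. We claim that $x'$ does not lie in the closure of any singular $\alpha$-resonant stratum $S'$. If it did, (\ref{near}) would give $x\in\overline{S'}$ and
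$$r(x)+1\leq r(x')\leq\dim S'\leq r(x)+1 .$$
Then $x'\in S'$ and $r(x')=r(x)+1$, which means that $y\in\Gamma$. This proves the claim.

By theorem \ref{thA}, $o(x')\leq\iota$ for all these points. Since the fixed subspace of $\lambda$ contains $\Gamma$, lemma \ref{scale} gives $o(x)\leq1+\iota$. Finally, $1+\iota\leq\mu$ by proposition \ref{factor}.
\end{proof}

\begin{corollary}\label{corB}
Let $D$ be locally quasi-homogeneous, with singular locus of dimension at most one. Then the order of any pole of $Z_f(s,\psi,\varphi)$ is at most the multiplicity of its real part as a root of $b_f$. In particular this holds for every locally quasi-homogeneous surface in $\CC^3$.
\end{corollary}

\begin{proof}
The singular strata have dimension $0$ or $1$, so proposition \ref{lt} and theorem \ref{thB} apply for every $\alpha$.
\end{proof}

\section{Examples and questions}

\begin{example}
(A quartic cone) Let $f=x_0h_3+h_4$, where $h_3$ and $h_4$ are general forms of degrees $3$ and $4$ in $x_1,x_2,x_3$. The singular locus is the $x_0$-axis. Along it, away from the origin, the transversal singularity is the cone $h_3=0$. So $D$ is locally quasi-homogeneous. It is not free, since its singular locus has codimension three in $\CC^4$.

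The logarithmic fields of $h_3$ are generated by the Euler field and the Hamiltonian fields, so the punctured axis is $1$-resonant. The logarithmic fields of $f$ vanish at the origin, and the linear ones are the multiples of the Euler field. So the origin is $1$-resonant and $\chi=4\eta_1$. Theorem \ref{thA} bounds the orders of the poles with real part $-1$ by $c_0(1)=3$, and proposition \ref{double} shows that $(s+1)^3$ divides $b_f$.
\end{example}

\begin{example}\label{cox}
(Coxeter discriminants) Let $f$ be the discriminant of a finite Coxeter group, written in basic invariants. It defines a locally quasi-homogeneous free divisor. We check that the order of each pole is at most the multiplicity of the corresponding root, although the hypothesis of theorem \ref{thB} may fail.

A stratum corresponds to a conjugacy class of parabolic subgroups $W_1\times\dots\times W_k$, with the $W_i$ irreducible. Its model is the product $g_1\cdots g_k$ of their discriminants, in separate variables. If $W_i$ has rank $n_i$ and Coxeter number $h_i$, the Euler field of $g_i$ has trace $n_i(h_i/2+1)$, and $g_i$ has degree $n_ih_i$. So on an $\alpha$-resonant stratum $\alpha=1/2+1/h_i$ for every $i$.

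The irreducible factors of a proper parabolic subgroup of $W_i$ have Coxeter numbers smaller than $h_i$. Hence, along a chain of $\alpha$-resonant strata, each group is obtained from the previous one by omitting factors. A chain which starts with $k$ factors thus has length at most $k$.

On the other hand, the origin is $\alpha$-resonant for each $g_i$, so $b_{g_i}(-\alpha)=0$ by proposition \ref{factor}. The Bernstein--Sato polynomial of a product in separate variables is the product of the Bernstein--Sato polynomials of the factors \cite{Le,SZ}. Hence $(s+\alpha)^k$ divides $b_f$, and theorem \ref{thA} gives the assertion.
\end{example}

\begin{problem}
Can the hypothesis on the strata in theorem \ref{thB} be removed? The first open case has two singular $\alpha$-resonant strata $S\subset\overline{S'}$ with $\dim S'\geq\dim S+2$. The curves $C_j$ are then replaced by cones over projective varieties of positive dimension, and the numbers $\eta_j(\delta)$ by cohomology classes on those varieties. The vanishing of such a class need not produce a one-parameter group as in proposition \ref{fix}.
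\end{problem}

\end{document}
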